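# Berezin–Li–Yau inequalities below exponent one, and the two-term Weyl law on the Heisenberg group

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Berezin–Li–Yau inequality bounds Riesz means of order γ ≥ 1 of Dirichlet eigenvalues by their Weyl term. Pólya's conjecture is the same bound for γ = 0. We prove that the bound holds, with the sharp constant, for some γ < 1 on every open set of finite measure, in ℝᵈ and in every Carnot group. It holds with a negative remainder of the order of the second Weyl term. In ℝᵈ we prove the same for Kröger's Neumann inequality. On the Heisenberg groups we also prove the two-term Weyl law for the counting function itself, for every bounded Lipschitz domain, with no hypothesis on periodic orbits or characteristic points.

## 1. Introduction

Let $G$ be a Carnot group of homogeneous dimension $Q\ge2$, with dilations $\delta_r$, left-invariant horizontal gradient $\nabla=(X_1,\dots,X_m)$ and sub-Laplacian $L=-\sum X_i^2$. The main examples are $\mathbb R^d$, where $Q=d$, and the Heisenberg group $\mathbb H^n=\mathbb R^{2n}_z\times\mathbb R_t$, where $Q=2n+2$ and
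$$X_j=\partial_{z_j}+\tfrac12z_{n+j}\partial_t,\qquad X_{n+j}=\partial_{z_{n+j}}-\tfrac12z_j\partial_t .$$

For an open set $\Omega\subset G$ of finite measure, let $\lambda_1\le\lambda_2\le\cdots$ be the Dirichlet eigenvalues of $L$, with orthonormal eigenfunctions $u_j$. Put
$$N(\lambda)=\#\{j:\lambda_j\le\lambda\},\qquad \mathcal R_\gamma(\lambda)=\sum_j(\lambda-\lambda_j)_+^\gamma .$$
The corresponding Weyl terms are $W|\Omega|\lambda^{Q/2}$ and $W_\gamma|\Omega|\lambda^{\gamma+Q/2}$. Here $W$ is the constant in (F2) below and $W_\gamma=W\int_0^1(1-E)^\gamma\,d(E^{Q/2})$. On $\mathbb R^d$, $W_\gamma$ is the usual semiclassical constant. On $\mathbb H^1$, $W=1/32$ and $W_1=1/96$.

We study two questions. For which $\gamma$ does
$$\mathcal R_\gamma(\lambda)\le W_\gamma|\Omega|\lambda^{\gamma+Q/2}\tag{1.1}$$
hold for all $\Omega$ and $\lambda$? And how large is the difference between the two sides?

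### Previous results

**The range of γ.** In $\mathbb R^d$, (1.1) holds for $\gamma\ge1$ by Berezin [2] and Li–Yau [17]. The reverse inequality for Neumann eigenvalues is due to Kröger [16]. These proofs use the convexity of $E\mapsto(\lambda-E)_+^\gamma$, which fails for $\gamma<1$.

The case $\gamma=0$ is Pólya's conjecture. It is known for special classes, including tiling domains [22] and balls [4]. A recent preprint of Tang and Wang [26] proves it for bounded simply connected planar domains. Frank and Larson [5] proved the Dirichlet and Neumann inequalities for some $\gamma<1$ on *convex* domains. To my knowledge, no exponent below one was known for general domains in any dimension $d\ge2$.

**Remainders.** The second Weyl term has relative size $\lambda^{-1/2}$. Melas [19] improved (1.1) by a term of relative size $\lambda^{-1}$. Remainders of the correct or nearly correct order are known with constants that depend on convexity, width or boundary geometry [5, 8, 10, 15]. With dependence on the volume alone, the known gains are exponentially small (Frank–Larson–Pfeiffer [7]) or of relative size $\lambda^{-1}$ (Wang–Xie [29]).

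**Two-term asymptotics.** In $\mathbb R^d$ these are known for $\mathcal R_\gamma$, $\gamma>0$, on Lipschitz domains [6]. For $N(\lambda)$ they are Weyl's conjecture, which Ivrii [12] proved for smooth domains whose periodic billiard orbits have measure zero.

**The Heisenberg group.** The leading asymptotics are in [21, 1, 9], and (1.1) for $\gamma\ge1$ is in [25, 9]. Kovařík, Ruszkowski and Weidl [13] proved on $\mathbb H^1$ that
$$\mathcal R_1(\lambda)\le\Big(\frac{|\Omega|}{96}\lambda^3-C(\Omega)\lambda^2\Big)_+ .$$
Assuming a Hardy inequality, they raised the exponent $2$ to at most $9/4$; see also [14]. They noted that the true order of the remainder was unknown.

### New results

We measure the boundary of $\Omega$ at scale $h$ by
$$K(\Omega,h)=\inf_{f\in C^\infty(G)}\big(\|1_\Omega-f\|_{L^1}+h\|\nabla f\|_{L^1}\big).$$
This is at most $|\Omega|$. As $h\downarrow0$, the ratio $K(\Omega,h)/h$ increases to the horizontal perimeter of $\Omega$, which may be infinite.

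**Theorem 1.** *There are $\gamma_0<1$ and $c>0$, depending only on $G$, such that for every open $\Omega\subset G$ of finite measure, every $\lambda>0$ and every $\gamma\ge\gamma_0$,*
$$\mathcal R_\gamma(\lambda)\le W_\gamma\lambda^{\gamma+Q/2}\big(|\Omega|-cK(\Omega,\lambda^{-1/2})\big),\tag{1.2}$$
$$\mathcal R_\gamma(\lambda)\le W_\gamma\lambda^{\gamma+Q/2}\big(|\Omega|-c|\Omega|^{1-1/Q}\lambda^{-1/2}\big)_+ .\tag{1.3}$$
*Moreover, for every $k\ge1$,*
$$\sum_{j\le k}\lambda_j\ge\frac Q{Q+2}(W|\Omega|)^{-2/Q}k^{1+2/Q}\big(1+ck^{-1/Q}\big).\tag{1.4}$$

**Theorem 2.** *For $d\ge2$ there are $\gamma_0<1$ and $c>0$ with the following property. If $\Omega\subset\mathbb R^d$ is open with finite measure and $\mu_j$ are the min–max values of its Neumann Laplacian, then for all $\lambda>0$ and $\gamma\ge\gamma_0$,*
$$\sum_j(\lambda-\mu_j)_+^\gamma\ge W_\gamma\lambda^{\gamma+d/2}\big(|\Omega|+cK(\Omega,\lambda^{-1/2})\big).$$

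Now let $\Omega\subset\mathbb H^n$ be a bounded domain that is Lipschitz in the Euclidean sense, with inner unit normal $\mathbf n$. Put $\mathbf n_H=(X_j\cdot\mathbf n)_{j=1}^{2n}$. The horizontal perimeter is $P_H(\Omega)=\int_{\partial\Omega}|\mathbf n_H|\,dS$.

For an open set $O\ni0$, let $p^O_s$ be its Dirichlet heat kernel at time $s$, evaluated at $(0,0)$. Write $p_s=p_s^{\mathbb H^n}$ and $O_\sigma=\{z_1>-\sigma\}$.

**Theorem 3.** *For every bounded Lipschitz domain $\Omega\subset\mathbb H^n$,*
$$N(\lambda)=W|\Omega|\lambda^{n+1}-\kappa_nP_H(\Omega)\lambda^{n+1/2}+o(\lambda^{n+1/2})\qquad(\lambda\to\infty),$$
*where*
$$\kappa_n=\frac1{\Gamma(n+3/2)}\int_0^\infty\big(p_1-p_1^{O_\sigma}\big)\,d\sigma\in(0,\infty).$$
*In particular, Pólya's inequality $N(\lambda)\le W|\Omega|\lambda^{n+1}$ holds for all sufficiently large $\lambda$.*

On $\mathbb H^1$, Theorems 1 and 3 give
$$\mathcal R_1\le\Big(\frac{|\Omega|}{96}\lambda^3-c|\Omega|^{3/4}\lambda^{5/2}\Big)_+,\qquad \mathcal R_1=\frac{|\Omega|}{96}\lambda^3-\frac25\kappa_1P_H(\Omega)\lambda^{5/2}+o(\lambda^{5/2}).$$
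This answers the question in [13]. The order of the remainder in (1.3) is optimal on $\mathbb H^n$ by Theorem 3, and on $\mathbb R^d$ by [6].

We do not prove Pólya's conjecture itself. The exponent $\gamma_0$ given by the proof is close to one, and we have not computed it.

**Method.** We show that (1.1) has a surplus of at least $cK$ at $\gamma=1$, and fails by at most $CK$ at $\gamma=1/2$. Because the same functional appears in both bounds, the surplus survives slightly below $\gamma=1$. The idea of spending a surplus at $\gamma=1$ in this way comes from [5].

Theorem 3 rests on a pointwise Weyl law, Theorem 10. Its error is integrable in the distance to the boundary, which the standard Euclidean error bound just fails to be.

## 2. Preliminaries

Let $d(x,y)$ be the Carnot–Carathéodory distance, $|x|=d(0,x)$ and $B_r=\{|x|<r\}$. Write $F(L)u(x)=\int k_F(y^{-1}x)u(y)\,dy$. For an operator $T$ with singular values $s_j(T)$, put $\|T\|_p^p=\sum s_j(T)^p$. In Sections 2–7, constants never depend on $\Omega$.

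We use the following standard facts.

* **(F1)** If $F$ is a real Schwartz function, then $k_F$ is a real Schwartz function and $k_F(x^{-1})=k_F(x)$ [11].
* **(F2)** There is $W>0$ such that $\|k_F\|_{L^2}^2=W\int_0^\infty|F|^2\,d(E^{Q/2})$ [3]. Hence $\operatorname{Tr}1_SF(L)1_S=|S|\,W\int_0^\infty F\,d(E^{Q/2})$ for $F\ge0$.
* **(F3)** $\|f\|_{L^{Q/(Q-1)}}\le C\|\nabla f\|_{L^1}$ for smooth $f\in L^1$ [28].
* **(F4)** $\|S+T\|_p^p\le\|S\|_p^p+\|T\|_p^p$ for $0<p\le1$ [18].

From the definition, $K(\Omega,h)$ is nondecreasing in $h$, the ratio $K(\Omega,h)/h$ is nonincreasing, and $K(\delta_r\Omega,rh)=r^QK(\Omega,h)$. We abbreviate $K=K(\Omega,1)$.

**Lemma 4.**

(a) $K\ge c\min(|\Omega|,|\Omega|^{1-1/Q})$.

(b) $\displaystyle\int_\Omega\int_{\Omega^c}(1+d(x,y))^{-Q-2}\,dy\,dx\le CK$.

(c) *If $s$ is a real Schwartz function and $w(x)=\int_\Omega s(y^{-1}x)\,dy$, then $K\le C_s\|1_\Omega-w\|_{L^2}^2$.*

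*Proof.* (a) If $\|1_\Omega-f\|_{L^1}<|\Omega|/2$, then Hölder's inequality and (F3) give
$$|\Omega|/2\le\int_\Omega|f|\le C|\Omega|^{1/Q}\|\nabla f\|_{L^1}.$$

(b) Integrating along a horizontal curve from $0$ to $g$ gives $\|f(\cdot\,g)-f\|_{L^1}\le|g|\,\|\nabla f\|_{L^1}$. Hence $\|1_\Omega(\cdot\,g)-1_\Omega\|_{L^1}\le(2+|g|)K$. Integrate this against $(1+|g|)^{-Q-2}\,dg$.

(c) We have $|\nabla w|\le\|\nabla s\|_{L^1}$. Take a smooth $\Phi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$, and put $f=\Phi(w)$. Outside the set $Z=\{|1_\Omega-w|\ge1/3\}$ we have $f=1_\Omega$ and $\nabla f=0$. Therefore $K\le C|Z|\le9C\|1_\Omega-w\|_{L^2}^2$. ∎

Define
$$D_\gamma(\lambda)=W_\gamma|\Omega|\lambda^{\gamma+Q/2}-\mathcal R_\gamma(\lambda).$$

## 3. The surplus at exponent one

**Proposition 5.** $D_1(1)\ge cK$.

*Proof.* Extend the $u_j$ by zero. Let $P$ be the projection in $L^2(G)$ onto the span of those with $\lambda_j<1$. Then $P'=1_\Omega-P$ is also a projection. We have
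$$\mathcal R_1(1)=\|(1-L)_+^{1/2}P\|_2^2-\|(L-1)_+^{1/2}P\|_2^2,\qquad W_1|\Omega|=\|(1-L)_+^{1/2}1_\Omega\|_2^2 .$$
Subtracting gives the familiar identity (compare [7])
$$D_1(1)=\|(1-L)_+^{1/2}P'\|_2^2+\|(L-1)_+^{1/2}P\|_2^2 .\tag{3.1}$$

Fix a nonzero $a\in C_c^\infty(0,1)$ with $0\le a\le(1-E)_+$. Fix $b\in C_c^\infty(\mathbb R)$ with $0\le b\le1$ and $b=1$ on $[0,2]$. Then $1-b\le(E-1)_+$ on $[0,\infty)$.

The operators $\alpha=a(L)^{1/2}$ and $\beta=(1-b(L))^{1/2}$ are contractions, and
$$\beta1_\Omega\alpha=(\beta P)\alpha+\beta(P'\alpha).$$
So (3.1) gives
$$\|\beta1_\Omega\alpha\|_2^2\le2D_1(1).\tag{3.2}$$

Note that $k_a(0)=\|k_{\sqrt a}\|_{L^2}^2>0$. Let $S$ be convolution with the Schwartz function $s=k_ak_b/k_a(0)$. For any real $v\in L^2\cap L^\infty$, acting by multiplication,
$$\|\beta v\alpha\|_2^2=k_a(0)\|v\|_{L^2}^2-\iint v(x)\,(k_ak_b)(y^{-1}x)\,v(y)\,dx\,dy=k_a(0)\langle v,(1-S)v\rangle .$$
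Thus the bounded operator $1-S$ is nonnegative, and so $(1-S)^2\le C(1-S)$. Taking $v=1_\Omega$ and using (3.2), we get
$$\|1_\Omega-S1_\Omega\|_{L^2}^2\le CD_1(1).$$
Lemma 4(c) completes the proof. ∎

## 4. The loss below exponent one

Fix $0<p<1$. Part (a) of the next lemma is known [23, 24], and its use for truncated convolution operators follows Sobolev [24]. Part (b) is needed only for Theorem 2.

**Lemma 6.** *Let $X,Y$ be bounded self-adjoint operators and let $\rho_t=(Y^2+t^2)^{-1/4}$. Then*

(a) $\|X_+^p-Y_+^p\|_1\le C_p\|X-Y\|_p^p$;

(b) $\displaystyle\|X_+^p-Y_+^p\|_1\le C_p\int_0^\infty t^{p-1}\|\rho_t(X-Y)\rho_t\|_1\,dt$.

*Proof.* For real $x$,
$$2i\sin(\pi p)\,x_+^p=e^{i\pi p/2}(ix)^p-e^{-i\pi p/2}(-ix)^p,\qquad(\pm ix)^p=\frac{\sin\pi p}\pi\int_0^\infty t^p\Big(\frac1t-\frac1{t\pm ix}\Big)dt .$$
With $\Delta_t=(X-it)^{-1}-(Y-it)^{-1}$, it follows that
$$\|X_+^p-Y_+^p\|_1\le C\int_0^\infty t^p\|\Delta_t\|_1\,dt .$$

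(a) We have $s_j(\Delta_t)\le\min(2/t,\ s_j(X-Y)/t^2)$, and $\int_0^\infty t^p\min(2/t,s/t^2)\,dt=C_ps^p$. Sum over $j$.

(b) Split $B=\rho_t(X-Y)\rho_t$ spectrally as $B_1+B_2$, with $\operatorname{rank}B_1\le2\|B\|_1$ and $\|B_2\|\le1/2$. Put $Y'=Y+\rho_t^{-1}B_2\rho_t^{-1}$. The operator $J=\rho_t(Y-it)\rho_t$ is unitary, so
$$(Y'-it)^{-1}-(Y-it)^{-1}=\rho_t\big[(J+B_2)^{-1}-J^{-1}\big]\rho_t$$
has trace norm at most $2\|B\|_1/t$. The resolvents of $X$ and $Y'$ differ by an operator of rank at most $2\|B\|_1$ and norm at most $2/t$. Hence $\|\Delta_t\|_1\le6\|B\|_1/t$. ∎

Next we replace $\Omega$ by a union of cells of unit size. Choose a maximal $1$-separated set $\{x_i\}\subset G$ and a Borel partition $\{V_i\}$ of $G$ with $x_iB_{1/2}\subset V_i\subset x_iB_1$. For $0<\varepsilon\le|B_{1/2}|/2$ put
$$I=\{i:|V_i\cap\Omega|\ge\varepsilon\},\qquad U=\bigcup_{i\in I}V_i .$$
The set $I$ is finite.

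**Lemma 7.** *For a real Schwartz function $F$:*

(a) $|U\triangle\Omega|\le C_\varepsilon K$;

(b) $\|1_UF(L)1_{U^c}\|_p^p\le C_{\varepsilon,p,F}K$;

(c) $\|1_{\Omega\setminus U}F(L)1_{\Omega\setminus U}\|\le C_F\,\varepsilon$.

*Proof.* By construction,
$$|V_i\cap\Omega|\ge\varepsilon\quad(i\in I),\qquad|V_j\setminus\Omega|\ge\varepsilon\quad(j\notin I).\tag{4.1}$$

(a) By (4.1), $|U\triangle\Omega|\le\varepsilon^{-1}\sum_i|V_i\cap\Omega|\,|V_i\setminus\Omega|$. Apply Lemma 4(b).

(b) After left translations, $1_{V_i}F(L)1_{V_j}$ has kernel $k_F(v^{-1}gu)$, where $g=x_j^{-1}x_i$ and $u,v$ range over subsets of $B_1$. Multiply this function by fixed smooth cutoffs in $u$ and $v$ that equal $1$ on $B_1$.

The group law is polynomial in exponential coordinates, and $k_F$ is Schwartz. So every derivative of the product in $(u,v)$ is $O((1+|g|)^{-M})$ for every $M$. Expand the product in a Fourier series on a fixed cube. This writes the operator as a sum of uniformly bounded rank-one operators, indexed by lattice points $l$, with coefficients $O((1+|l|)^{-M}(1+|g|)^{-M})$. By (F4),
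$$\|1_{V_i}F(L)1_{V_j}\|_p^p\le C(1+d(x_i,x_j))^{-Q-2}.$$
For $i\in I$ and $j\notin I$, (4.1) bounds the right side by
$$C\varepsilon^{-2}\int_{V_i\cap\Omega}\int_{V_j\setminus\Omega}(1+d(x,y))^{-Q-2}\,dy\,dx .$$
Sum over these pairs, using (F4) and Lemma 4(b).

(c) By Schur's test, the norm is at most
$$\varepsilon\sup_x\sum_j\sup_{y\in V_j}|k_F(y^{-1}x)|\le C_F\,\varepsilon .\qquad∎$$

**Proposition 8.** $D_p(1)\ge-C_pK$.

*Proof.* Choose $\psi\in C_c^\infty(\mathbb R)$ with $\psi=2-E$ on $[0,1]$ and $(2-E)_+\le\psi\le1$ on $[1,\infty)$. The bounded operator $H=\psi(L)-1$ satisfies
$$H\ge1-L,\qquad H_+=(1-L)_+ .$$
For a set $S$ write $H_S=1_SH1_S$. Put $T=\Omega\setminus U$. By Lemma 7(c) we can fix $\varepsilon$, depending only on $\psi$ and $G$, so that $H_T\le0$.

On the span of $u_1,\dots,u_j$, the quadratic form of $H_{U\cup T}$ is at least $1-\lambda_j$. The min–max principle gives
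$$\mathcal R_p(1)\le\operatorname{Tr}(H_{U\cup T})_+^p .$$

The difference $H_{U\cup T}-(H_U+H_T)$ equals $1_U\psi(L)1_T$ plus its adjoint. Also $(H_U+H_T)_+=(H_U)_+$. Since $T\subset U^c$, Lemmas 6(a) and 7(b) give
$$\operatorname{Tr}(H_{U\cup T})_+^p\le\operatorname{Tr}(H_U)_+^p+CK .$$

Applied to $H$ and $H_U+H_{U^c}$, the same lemmas give
$$\big\|H_+^p-(H_U)_+^p-(H_{U^c})_+^p\big\|_1\le CK .$$
Multiply on both sides by $1_U$, take the trace, and use (F2):
$$\operatorname{Tr}(H_U)_+^p\le\operatorname{Tr}1_U(1-L)_+^p1_U+CK=W_p|U|+CK .$$
Finally, $|U|\le|\Omega|+CK$ by Lemma 7(a). ∎

## 5. Proof of Theorem 1

By scaling, Proposition 8 gives, for $0<\lambda\le1$,
$$D_{1/2}(\lambda)\ge-C\lambda^{(Q+1)/2}K(\Omega,\lambda^{-1/2})\ge-CK .\tag{5.1}$$
For $\gamma>1/2$ let $b_\gamma=\int_0^1(1-s)^{1/2}s^{\gamma-3/2}\,ds$. The identity
$$b_\gamma x_+^\gamma=\int_0^\infty(x-s)_+^{1/2}s^{\gamma-3/2}\,ds$$
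yields $b_\gamma D_\gamma(1)=\int_0^1D_{1/2}(1-s)\,s^{\gamma-3/2}\,ds$. Hence, for $1/2<\gamma<1$,
$$b_\gamma D_\gamma(1)=b_1D_1(1)+\int_0^1D_{1/2}(1-s)\big(s^{\gamma-3/2}-s^{-1/2}\big)\,ds .$$
The weight in the last integral is nonnegative. Proposition 5 and (5.1) therefore give
$$b_\gamma D_\gamma(1)\ge\Big[b_1c-C\Big(\frac1{\gamma-1/2}-2\Big)\Big]K .$$
Choose $\gamma_0<1$ so close to $1$ that the bracket is positive. After scaling, this is (1.2) for $\gamma=\gamma_0$.

Since $K(\Omega,h)$ is nondecreasing in $h$, we have for all $\lambda'\le\lambda$
$$\mathcal R_{\gamma_0}(\lambda')\le W_{\gamma_0}\lambda'^{\,\gamma_0+Q/2}\big(|\Omega|-cK(\Omega,\lambda^{-1/2})\big).$$
Integrating against $(\lambda-\lambda')^{\gamma-\gamma_0-1}\,d\lambda'$ gives (1.2) for all $\gamma>\gamma_0$.

For (1.3) we may assume $\lambda>\lambda_1$. From $\lambda_1\le\mathcal R_1(2\lambda_1)\le W_1|\Omega|(2\lambda_1)^{1+Q/2}$ we get $\lambda^{-1/2}\le C|\Omega|^{1/Q}$. Lemma 4(a), rescaled, then gives
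$$K(\Omega,\lambda^{-1/2})\ge c\lambda^{-1/2}|\Omega|^{1-1/Q},$$
and (1.3) follows.

For (1.4), use $\sum_{j\le k}\lambda_j\ge k\lambda-\mathcal R_1(\lambda)$ with $\lambda=(k/(W|\Omega|))^{2/Q}$. Apply (1.2), noting that $W_1=2W/(Q+2)$ and, by Lemma 4(a), $K(\Omega,\lambda^{-1/2})\ge c|\Omega|k^{-1/Q}$. ∎

## 6. Proof of Theorem 2

Here $G=\mathbb R^d$. Put
$$D^N_\gamma(\lambda)=\sum_j(\lambda-\mu_j)_+^\gamma-W_\gamma|\Omega|\lambda^{\gamma+d/2}\in(-\infty,\infty].$$
By the argument of Section 5, it suffices to prove $D_1^N(1)\ge cK$ and $D_p^N(1)\ge-C_pK$ for $0<p<1$.

Let $\sigma:[0,\infty)\to[0,1]$ be such that $E\sigma(E)^2$ is bounded, and write $\sigma$ also for $\sigma(L)$. Define a bounded self-adjoint operator $T$ on $L^2(\mathbb R^d)$ by
$$\langle u,Tu\rangle=\int_\Omega\big(|\sigma u|^2-|\nabla\sigma u|^2\big).$$
The map $u\mapsto(\sigma u)|_\Omega$ is an $L^2$ contraction with range in $H^1(\Omega)$. It is injective on any subspace where $T$ is positive definite. So min–max gives
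$$\sum_j(1-\mu_j)_+^\gamma\ge\operatorname{Tr}T_+^\gamma .$$

**The surplus.** Take $\sigma=\min(1,E^{-1/2})$, so that $\|T\|\le1$. Let $\Pi=1_{[0,1]}(L)$. Then $\Pi T\Pi$ is trace class, with trace $W_1|\Omega|$. We may assume $\operatorname{Tr}T_+<\infty$. Since $T_\pm\ge T_\pm^2$,
$$D_1^N(1)\ge\operatorname{Tr}T_+-\operatorname{Tr}\Pi T\Pi=\operatorname{Tr}\Pi^\perp T_+\Pi^\perp+\operatorname{Tr}\Pi T_-\Pi\ge\tfrac12\|\Pi^\perp T\Pi\|_2^2 .$$
In Fourier variables, $\|\Pi^\perp T\Pi\|_2^2=c_d\int m(\zeta)|\widehat{1_\Omega}(\zeta)|^2\,d\zeta$, where
$$m(\zeta)=\int_{|\xi|<1<|\xi+\zeta|}\frac{(1-\xi\cdot(\xi+\zeta))^2}{|\xi+\zeta|^2}\,d\xi .$$
This function is continuous, positive for $\zeta\ne0$, and tends to $\int_{|\xi|<1}\xi_1^2\,d\xi$ at infinity. So $m\ge c$ on $\{|\zeta|\ge1\}$. With $b$ as in Section 3, Lemma 4(c) gives
$$D_1^N(1)\ge c\|1_\Omega-b(L)1_\Omega\|_{L^2}^2\ge c'K .$$

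**The loss.** Now take $\sigma$ smooth, compactly supported and equal to $1$ on $[0,1]$. Put $H=\sigma^2(1-L)$, so that $H_+=(1-L)_+$ and $T\ge H-\sigma1_{\Omega^c}\sigma$.

Take $U$ as in Lemma 7, with $\varepsilon=|B_{1/2}|/2$, and put $V=\sigma1_{U\setminus\Omega}\sigma$. Then
$$1_UT1_U\ge X:=1_U(H-V-\sigma1_{U^c}\sigma)1_U,$$
so $\operatorname{Tr}T_+^p\ge\operatorname{Tr}X_+^p$.

Let $Y=X+H_{U^c}$. The difference $Y-(H-V)$ is a finite sum of products of uniformly bounded operators. Each product contains $1_UH1_{U^c}$, $1_U\sigma1_{U^c}$, or one of their adjoints. Lemmas 6(a) and 7(b) give
$$\|Y_+^p-(H-V)_+^p\|_1\le CK .$$
Since $V\ge0$, the trace norm in Lemma 6(b) is a trace, which (F2) computes. Using $\int_0^\infty t^{p-1}(y^2+t^2)^{-1/2}dt=C|y|^{p-1}$, we find
$$\|(H-V)_+^p-H_+^p\|_1\le C|U\setminus\Omega|\int_0^\infty\sigma^{2p}|1-E|^{p-1}\,d(E^{d/2})\le CK .$$
Add these two bounds, compress to $U$ and take the trace:
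$$\operatorname{Tr}X_+^p\ge W_p|U|-CK\ge W_p|\Omega|-C'K .\qquad∎$$

## 7. A pointwise Weyl law on the Heisenberg group

From now on $G=\mathbb H^n$. Let $O\ni0$ be any open set and let $A$ be its Dirichlet sub-Laplacian.

The heat kernel of $A$ is the transition density of horizontal Brownian motion killed on leaving $O$. Hence $p_s^O$ increases with $O$, and
$$0\le p_s^O-p_s^{O\cap B_\rho}\le p_s-p_s^{B_\rho}\longrightarrow0\qquad(\rho\to\infty).\tag{7.1}$$

Let $\mu_O$ be the spectral measure of $A$ at the point $0$, so that $p_s^O=\int e^{-sE}d\mu_O(E)$. For $F\in L^2(\mu_O)$, let $k_F^O\in L^2(O)$ be the kernel of $F(A)$ with one variable at $0$. Then
$$\|k_F^O\|^2=\int|F|^2d\mu_O,\qquad\Phi(A)k_F^O=k_{\Phi F}^O$$
for bounded $\Phi$. From $p_s^O\le p_s=Cs^{-n-1}$ we get
$$\mu_O([0,\lambda])\le C\lambda^{n+1}.\tag{7.2}$$

Define $r(O)=W-\mu_O([0,1])$. For $x\in\Omega$, translation and scaling give
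$$W\lambda^{n+1}-\sum_{\lambda_j\le\lambda}|u_j(x)|^2=\lambda^{n+1}\,r\big(\delta_{\sqrt\lambda}(x^{-1}\Omega)\big).\tag{7.3}$$

We use the Landau level expansion [27]
$$k_F=\sum_{k\ge0}G_k[F],\qquad G_k[F](z,t)=\frac1{(2\pi)^{n+1}}\int_{\mathbb R}F(\nu|\tau|)\,\ell_k\big(\tfrac12|\tau||z|^2\big)e^{i\tau t}|\tau|^n\,d\tau .$$
Here $\nu=2k+n$, and $\ell_k(s)=L_k^{n-1}(s)e^{-s/2}$ is a Laguerre function. The summands are mutually orthogonal, and $\Phi(L)G_k[F]=G_k[\Phi F]$. Moreover,
$$\int\ell_k\big(\tfrac12|\tau||z|^2\big)^2dz=\Big(\frac{2\pi}{|\tau|}\Big)^n\binom{k+n-1}k,\qquad\text{so}\quad\|G_k[F]\|^2\le\frac C{\nu^2}\int_0^\infty|F|^2E^n\,dE .\tag{7.4}$$

Fix $0<\varepsilon<1/4$ and suppose $B_R\subset O$ with $R$ large. Call a quantity *negligible* if it is $O(R^{-M})$ for every $M$, uniformly in $O$ and in the parameters $k,E_0$ below. Write $f\approx g$ if $\|f-g\|_{L^2}$ is negligible. Let $P=1_{[0,1]}(A)$, extended by zero to a projection in $L^2(\mathbb H^n)$.

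Finite propagation speed resolves energies only to accuracy about $1/R$. The next lemma shows that on the $k$-th Landau level the accuracy improves to about $\nu/R^2$.

**Lemma 9.** *Let $\nu\le R^{1-\varepsilon}$ and $\eta=\nu R^{-2+2\varepsilon}$. Let $\varphi$ be supported in $[E_0-\eta,E_0+\eta]\subset[1/2,2]$, with $|\varphi^{(j)}|\le C_j\eta^{-j}$ for all $j\ge0$. Put $g=G_k[\varphi]$. Then $Pg\approx g$ if $E_0\le1-R^\varepsilon\eta$, and $Pg\approx0$ if $E_0\ge1+R^\varepsilon\eta$.*

*Proof.* We first show that for every $M$,
$$\big\||z|^{2M}g\big\|+\|t^Mg\|\le C_M(\nu/\eta)^M=C_MR^{(2-2\varepsilon)M}.\tag{7.5}$$
Call a function a *block of order $M$* if its Fourier transform in $t$ is
$$\nu^{-n}\tilde\varphi(\pm\nu\tau)\,\ell_j\big(\tfrac12|\tau||z|^2\big),$$
where $|j-k|\le M$ and $\tilde\varphi$ satisfies the hypotheses on $\varphi$, with constants that may depend on $M$. By (7.4), such a block has norm at most $C_M$. The function $g$ is a sum of two blocks of order $0$.

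With $\ell_{-1}=0$, the Laguerre recurrences are
$$s\ell_j=(2j+n)\ell_j-(j+1)\ell_{j+1}-(j+n-1)\ell_{j-1},$$
$$2s\ell_j'=(j+1)\ell_{j+1}-n\ell_j-(j+n-1)\ell_{j-1}.$$
On the support of a block, $|\tau|^{-1}=\nu/E$ with $E=\nu|\tau|\in[1/2,2]$. So multiplication by $|z|^2=2s/|\tau|$ produces at most three blocks of the next order, each multiplied by $\nu^2$.

Multiplication by $t$ acts as $i\partial_\tau$. It produces at most three such terms, and one further block multiplied by $\nu/\eta$. Since $\nu\eta\le1$, we have $\nu^2\le\nu/\eta$, and (7.5) follows by induction.

Because $|(z,t)|^2\le C(|z|^2+|t|)$, (7.5) shows that $g$ is negligible outside $B_{R/4}$. The same holds for each
$$g_j=\eta^{-j}(L-E_0)^jg=G_k\big[((E-E_0)/\eta)^j\varphi\big],$$
and hence for $Lg_j$. For a cutoff $\zeta$, integration by parts gives
$$\|\zeta\nabla g_j\|^2\le2\|\zeta Lg_j\|\,\|\zeta g_j\|+4\|g_j\nabla\zeta\|^2 .$$
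So $\nabla g_j$ is negligible outside $B_{R/2}$.

Let $\chi=\chi_1\circ\delta_{1/R}$, where $\chi_1\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. Then $\chi g_j\in C_c^\infty(O)$ and
$$(A-E_0)\chi g_j\approx\eta\,\chi g_{j+1}.$$
Put $\Pi=1_O-P$ in the first case of the lemma and $\Pi=P$ in the second. On the range of $\Pi$ we have $|A-E_0|\ge R^\varepsilon\eta$. Since $\eta\ge R^{-2}$,
$$\|\Pi\chi g_j\|\le R^{-\varepsilon}\|\Pi\chi g_{j+1}\|+\text{negligible}.$$
Iterating gives $\Pi\chi g\approx0$. As $\chi g\approx g$, the lemma follows. ∎

**Theorem 10.** *For every $\epsilon>0$ there is $C_\epsilon$ such that $|r(O)|\le C_\epsilon(1+R)^{-2+\epsilon}$ whenever $B_R\subset O$.*

*Proof.* By (7.2) we may assume that $R$ is large. Put $\omega=R^{-1+\varepsilon}$. Choose smooth functions $0\le F_0\le F\le1$, with $j$-th derivatives $O(\omega^{-j})$, such that

* $F_0=1$ for $E\le1-\omega$ and $F_0=0$ for $E\ge1$;
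* $F=1$ for $E\le1$ and $F=0$ for $E\ge1+\omega$.

**Step 1: $k_F^O\approx k_F$ and $k_{F_0}^O\approx k_{F_0}$.** The wave equation for $L$ has propagation speed one for the distance $d$ [20]. So for $u\in C_c^\infty(B_{R/4})$ and $|s|\le R/2$, the function $\cos(s\sqrt L)u$ lies in $C_c^\infty(O)$. By uniqueness it equals $\cos(s\sqrt A)u$. Consequently $f(\sqrt A)$ and $f(\sqrt L)$ have the same kernel at $0$ whenever $f$ is even and Schwartz with $\operatorname{supp}\hat f\subset[-R/2,R/2]$.

Now let $f(\xi)=F(\xi^2)$. Define $f_R$ by multiplying $\hat f$ by an even cutoff at scale $R$, equal to $1$ on $[-R/4,R/4]$ and supported in $[-R/2,R/2]$. Every derivative of $\hat f(s)$ is $O((\omega|s|)^{-M})$ for every $M$, and $\omega R=R^\varepsilon$. Therefore
$$|f-f_R|(\xi)\le C_MR^{-M}(1+|\xi|)^{-M}\quad\text{for every }M .$$
With (7.2) and (F2), this proves the claim for $F$. The proof for $F_0$ is the same.

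In particular,
$$\mu_O([0,1])=\|Pk_F^O\|^2=\|Pk_F\|^2+\text{negligible},\qquad Pk_{F_0}\approx k_{F_0}.$$

**Step 2: decomposition.** Choose $0\le\theta\in C_c^\infty(-1,1)$ with $\sum_{i\in\mathbb Z}\theta(\cdot-i)=1$. For $\nu\le R^{1-\varepsilon}$ put $\eta_k=\nu R^{-2+2\varepsilon}\le\omega$ and
$$g_{k,i}=G_k\Big[(F-F_0)\,\theta\Big(\frac{E-1}{\eta_k}-i\Big)\Big].$$
At most $CR^3$ of these functions are nonzero. Each has the form in Lemma 9, with $E_0=1+i\eta_k$. Write $k_F=a+b+c$, where
$$a=k_{F_0}+\sum_{\nu\le R^{1-\varepsilon}}\ \sum_{i\le-R^\varepsilon}g_{k,i},\qquad c=\sum_{\nu\le R^{1-\varepsilon}}\ \sum_{i\ge R^\varepsilon}g_{k,i}.$$
By Step 1 and Lemma 9, $Pa\approx a$ and $Pc\approx0$.

The remainder has the form $b=\sum_kG_k[\beta_k]$ with $0\le\beta_k\le1$. For $\nu\le R^{1-\varepsilon}$, $\beta_k$ is supported in $|E-1|\le2R^\varepsilon\eta_k$. For larger $\nu$, it is supported in $|E-1|\le\omega$. Orthogonality and (7.4) give
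$$\|b\|^2\le C\sum_{\nu\le R^{1-\varepsilon}}\frac{R^\varepsilon\eta_k}{\nu^2}+C\sum_{\nu>R^{1-\varepsilon}}\frac\omega{\nu^2}\le CR^{-2+4\varepsilon}.$$

**Step 3: cancellation.** Up to negligible errors,
$$\mu_O([0,1])=\|a+Pb\|^2=\|a\|^2+2\operatorname{Re}\langle a,b\rangle+\|Pb\|^2 .$$
The free projection $P_0=1_{[0,1]}(L)$ satisfies $P_0a=a$ and $P_0c=0$. Hence
$$W=\|P_0k_F\|^2=\|a\|^2+2\operatorname{Re}\langle a,b\rangle+\|P_0b\|^2 .$$
Subtracting gives $|r(O)|\le\|b\|^2+\text{negligible}\le CR^{-2+4\varepsilon}$. Since $\varepsilon$ can be taken arbitrarily small, the theorem follows. ∎

## 8. Proof of Theorem 3

Put $r_*(\sigma)=r(O_\sigma)$. Since $B_\sigma\subset O_\sigma$, Theorem 10 shows that $r_*\in L^1(0,\infty)$.

Write $O^h\to O$ as $h\to0$ if every compact subset of $O$ eventually lies in $O^h$, and every compact set disjoint from $\overline O$ is eventually disjoint from $O^h$.

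**Lemma 11.** *For all $\sigma>0$ outside a fixed countable set, $O^h\to O_\sigma$ implies $r(O^h)\to r_*(\sigma)$.*

*Proof.* Let $0<\sigma'<\sigma<\sigma''$ and $\rho>0$. For small $h$,
$$O_{\sigma'}\cap B_\rho\subset O^h\cap B_\rho\subset O_{\sigma''}.$$
Use monotonicity and (7.1), and let $\rho\to\infty$. This shows that all limit points of $p_s^{O^h}$ lie between $p_s^{O_{\sigma'}}$ and $p_s^{O_{\sigma''}}$.

By scaling, $p_s^{O_\sigma}=\sigma^{-Q}p_{s/\sigma^2}^{O_1}$, which is continuous in $\sigma$. Hence $p_s^{O^h}\to p_s^{O_\sigma}$ for all $s>0$.

The continuity theorem for Laplace transforms now gives $\mu_{O^h}([0,1])\to\mu_{O_\sigma}([0,1])$, provided $\mu_{O_\sigma}(\{1\})=0$. Since $\mu_{O_\sigma}(\{1\})=\sigma^{-Q}\mu_{O_1}(\{\sigma^2\})$, this condition fails for only countably many $\sigma$. ∎

Let $h=\lambda^{-1/2}$ and $\Omega_{x,h}=\delta_{1/h}(x^{-1}\Omega)$. Integrating (7.3) over $\Omega$ gives
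$$\frac{W|\Omega|\lambda^{n+1}-N(\lambda)}{\lambda^{n+1/2}}=\frac1h\int_\Omega r(\Omega_{x,h})\,dx .\tag{8.1}$$

**Domination.** Let $\operatorname{dist}$ denote Euclidean distance. The fields $X_j$ are bounded on $\overline\Omega$, so $d(x,\Omega^c)\ge c\operatorname{dist}(x,\partial\Omega)$, where $c$ now depends on $\Omega$. Theorem 10 gives
$$|r(\Omega_{x,h})|\le C\big(1+\operatorname{dist}(x,\partial\Omega)/h\big)^{-3/2}.\tag{8.2}$$

Take a finite continuous partition of unity on $\overline\Omega$, each member of which is compactly supported either in $\Omega$ or in a Lipschitz boundary chart. By (8.2), members of the first kind contribute $O(h^{1/2})$ to (8.1).

Let $\chi$ be a member of the second kind. In its chart, $\Omega$ lies above a Lipschitz graph in some unit direction $\mathbf e$. Write $x=y+hs\mathbf e$, with $y$ on the graph and $s>0$. The contribution of $\chi$ to (8.1) is
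$$\int\!\!\int_0^\infty\chi(y+hs\mathbf e)\,r(\Omega_{y+hs\mathbf e,\,h})\,(\mathbf n(y)\cdot\mathbf e)\,ds\,dS(y).\tag{8.3}$$
On the support of $\chi$ we have $\operatorname{dist}(x,\partial\Omega)\ge chs$. So the integrand is bounded by $C(1+s)^{-3/2}$.

**The pointwise limit.** Fix $s>0$ and a point $y$ at which the graph is differentiable. Almost every $y$ is such a point. Locally uniformly in $(z,t)$, the group law gives
$$(y+hs\mathbf e)\cdot\delta_h(z,t)=y+h\Big(s\mathbf e+\sum_jz_jX_j(y)\Big)+O(h^2).$$
By differentiability at $y$,
$$\Omega_{y+hs\mathbf e,\,h}\to\{(z,t):\ z\cdot\mathbf n_H(y)>-s\,\mathbf n(y)\cdot\mathbf e\}.$$

If $\mathbf n_H(y)=0$, the limit is all of $\mathbb H^n$. Then $r(\Omega_{y+hs\mathbf e,h})\to0$ by Theorem 10.

If $\mathbf n_H(y)\ne0$, a rotation in $U(n)$ carries the limit to $O_\sigma$, with $\sigma=s\,(\mathbf n\cdot\mathbf e)/|\mathbf n_H|$. Such rotations preserve $L$. By Lemma 11, $r(\Omega_{y+hs\mathbf e,h})\to r_*(\sigma)$ for almost every $s$.

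By dominated convergence and the substitution $s\mapsto\sigma$, (8.3) tends to
$$\int_0^\infty r_*(\sigma)\,d\sigma\int_{\partial\Omega}\chi\,|\mathbf n_H|\,dS .$$
Summing over the partition, (8.1) tends to $\kappa P_H(\Omega)$, where $\kappa=\int_0^\infty r_*\,d\sigma$.

**The constant.** By scaling,
$$p_1-p_1^{O_\sigma}=\int_0^\infty e^{-\lambda}\lambda^{n+1}r_*(\sigma\sqrt\lambda)\,d\lambda .$$
Integrating in $\sigma$ and using Fubini's theorem gives $\kappa=\kappa_n$.

Finally, integrating the asymptotics of $N$ gives
$$D_1(\lambda)=\frac{\kappa_nP_H(\Omega)}{n+3/2}\,\lambda^{n+3/2}+o(\lambda^{n+3/2}).$$
By (1.3), $D_1(\lambda)\ge c|\Omega|^{1-1/Q}\lambda^{n+3/2}$ for large $\lambda$. Hence $\kappa_nP_H(\Omega)>0$, which completes the proof. ∎
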